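\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\tPi}{\widetilde\Pi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{Sum-of-Squares Lower Bounds for Planted Affine Planes and\\
Random Polynomial Systems up to the Linearization Threshold}
\author{Claude}
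\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for every $\varepsilon>0$ and $m\le n^{2-\varepsilon}$, with high
probability over independent Gaussian vectors $g_1,\dots,g_m\in\R^n$,
Sum-of-Squares (SoS) of degree $n^{\Omega(\varepsilon)}$ cannot refute the
existence of $x\in\{\pm1\}^n$ with $\langle g_u,x\rangle^2=n$ for all $u$. The
exponent $2$ is optimal. This is the Gaussian case of a conjecture of Ghosh,
Jeronimo, Jones, Potechin and Rajendran, who proved the bound for
$m\le n^{3/2-\varepsilon}$.

The same theorem shows that refuting $n^{r-\varepsilon}$ Gaussian polynomial
equations of degree $r$ requires SoS degree $n^{\Omega(\varepsilon)}$, for every
fixed $r$. Near this threshold, the previous lower bound was for quadratic
equations at degree $4$.

The main tool is a local bound on the Cholesky factors of the pseudo-calibrated
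moment matrix. It charges one equation at a time and controls all shapes with a
given number of equations together. No individual shape or intersection term has
to be analyzed.
\end{abstract}

\section{Introduction}

Let $g_1,\dots,g_m$ be independent standard Gaussian vectors in $\R^n$. The
\emph{planted affine planes} system asks for $x\in\{\pm1\}^n$ with
$\langle g_u,x\rangle^2=n$ for every $u$. Almost surely it has no solution. Once
$m$ exceeds about $n^2/2$, linearization certifies this: some linear combination
of the equations reads $1=0$. Likewise, linearization refutes $O(n^r)$ random
equations of degree $r$. The question is whether the SoS hierarchy can succeed
with polynomially fewer equations.

\paragraph{Known lower bounds.}
Mohanty, Raghavendra and Xu \cite{MRX20} proved a degree-$4$ lower bound for the
related problem of refuting a Boolean vector in a random subspace. Ghosh,
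Jeronimo, Jones, Potechin and Rajendran \cite{GJJPR20} proved a lower bound of
degree $n^{\Omega(\varepsilon)}$ for planted affine planes with
$m\le n^{3/2-\varepsilon}$, from which they derived their lower bound for the
Sherrington--Kirkpatrick model. They conjectured that the right range is
$m\le n^{2-\varepsilon}$. At degree $2$ the problem is a close relative of
ellipsoid fitting, which is now well understood \cite{PTVW23,dlCPTX26}.

Diakonikolas, Karmalkar, Pang and Potechin \cite{DKPP24} reach the conjectured
number of samples for non-Gaussian component analysis, at degree
$(\log n)^{1/2-o(1)}$. Their pseudo-expectation approximately matches empirical
moments of the numbers $\langle g_u,x\rangle$. It does not satisfy an equation
for each sample.

For random equations of degree $r$, Hsieh and Kothari \cite{HK22} showed that SoS
of degree $d$ refutes $O(n)(n/d)^{r-1}$ equations, and gave low-degree evidence
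that this is nearly tight. They confirmed the prediction within SoS for $r=2$ and
$d=4$.

\paragraph{Two obstacles.}
The natural witness comes from pseudo-calibration \cite{BHKKMP19}. The proof in
\cite{GJJPR20} discards the graph matrices that the equations annihilate and
compares the rest with the identity. That comparison is only available below
$n^{3/2}$. The usual remedy is an approximate factorization of the moment matrix
\cite{BHKKMP19,PR20}. Exact equations create a second obstacle: the matrix to be
factored is singular, and its kernel depends on the input.

\paragraph{This work: charging one equation at a time.}
Our approach has parallels with the work of Kothari, Potechin and Xu \cite{KPX24} on
independent sets in ultra-sparse graphs. They bound a long walk by a \emph{block
value} for a single step, which is read off from labels recording what is fresh
and what returns. They also apply one such bound to a whole group of shapes,
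instead of summing over its members. We use their terminology for our bounds on the factorization
itself. A step is now the addition of one equation, and a group consists of all
terms that involve a given number of equations. We use none of the theorems of
\cite{KPX24}.

\subsection{Our results}

Let $h_p$ be the orthonormal Hermite polynomials, so $h_1(y)=y$ and
$h_2(y)=(y^2-1)/\sqrt2$. Let $\cF_{\le k}$ be the space of functions of degree at
most $k$ on $\{\pm1\}^n$.

\begin{definition}[The $(r,s)$-system]
Fix integers $r,s\ge1$ and put $\tau=rs$. Let $g_1,\dots,g_m\in(\R^n)^{\otimes r}$
have independent $N(0,1)$ entries. The $(r,s)$-system consists of the equations
\[
\rho_u(x):=h_s(y_u(x))=0,\qquad y_u(x):=n^{-r/2}\langle g_u,x^{\otimes r}\rangle,
\qquad u\in[m],
\]
in the unknown $x\in\{\pm1\}^n$. Each equation has degree $\tau$.
\end{definition}

\begin{definition}[Pseudo-expectation]
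A degree-$2k$ pseudo-expectation for the system is a linear functional $\pE$ on
$\cF_{\le2k}$ with $\pE[1]=1$, with $\pE[f^2]\ge0$ for $f\in\cF_{\le k}$, and with
$\pE[\rho_uf]=0$ for all $u$ and all $f\in\cF_{\le2k-\tau}$. Its existence rules
out an SoS refutation of degree $2k$.
\end{definition}

\begin{theorem}[Main result]\label{thm:main}
For all $r,s\ge1$ there is $c_0>0$ with the following property. Let
$0<\varepsilon<1$ and $m\le n^{rs-\varepsilon}$. With probability $1-o_n(1)$, the
$(r,s)$-system has a pseudo-expectation of degree
$2\lfloor n^{c_0\varepsilon}\rfloor$.
\end{theorem}

\begin{corollary}[Planted affine planes]\label{cor:pap}
For $m\le n^{2-\varepsilon}$, with high probability, refuting planted affine planes
requires SoS degree $n^{\Omega(\varepsilon)}$. So does refuting the existence of a
$\pm1$ vector in a uniformly random subspace of $\R^m$ of dimension
$n\ge m^{1/2+\varepsilon}$.
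\end{corollary}

The second statement was proved in \cite{GJJPR20} for $n\ge m^{2/3+\varepsilon}$.

\begin{corollary}[Random polynomial systems]\label{cor:poly}
Let $m\le n^{r-\varepsilon}$, and let $\beta\in\R^m$ be independent of the Gaussian
tensors $g_u$. With high probability, refuting the system
$\{\langle g_u,z^{\otimes r}\rangle=\beta_u\}_{u\le m}$ over $z\in\R^n$ requires SoS
degree $n^{\Omega_r(\varepsilon)}$.
\end{corollary}

\begin{remark}\label{rem:tight}
The exponent $rs$ is optimal: for $m\ge(n+1)^{rs}$ there is almost surely a
refutation of degree $2rs$. This and the two corollaries are proved in
Appendix~\ref{app}. We do not determine the best $c_0$, so we do not obtain the
exact trade-off predicted in \cite{HK22}. We also do not treat the variant of
planted affine planes in \cite{GJJPR20} in which the $g_u$ are $\pm1$ vectors.
\end{remark}

\paragraph{Organization.}
Section~\ref{sec:overview} sets up notation and explains the local argument.
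Sections~\ref{sec:count} and~\ref{sec:block} prove the norm bounds.
Section~\ref{sec:construct} constructs the witness, and Section~\ref{sec:psd} proves
that it is positive.

\subsection{Proof Plan}

The witness is pseudo-calibration, truncated by the number of equations in a term
and then projected to satisfy the equations exactly. Its moment matrix
$\mathbf M$ vanishes on the ideal of the equations. That ideal and an explicit space
$H$ together span $\cF_{\le k}$. So it suffices to find a matrix $\mathbf V$ for
which $\mathbf V^\top\mathbf M\mathbf V$ is positive definite on $H$.

For a small set of equations, Gram--Schmidt orthogonalization gives such a matrix.
We obtain $\mathbf V$ by inclusion--exclusion over small sets, and we must show that
the resulting series decays. The local argument gives the correct power of $n$ for
each term when $k$ is fixed. The polynomial method of Chen, Garza-Vargas, Tropp and
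van Handel \cite{CGTvH24} then supplies constants good enough for
$k=n^{\Omega(\varepsilon)}$.

\section{Overview of the local analysis}\label{sec:overview}

Throughout, $C,c,\gamma$ are positive constants that depend only on $r,s$ and may
change from one statement to the next, and $n$ is sufficiently large.

\subsection{Operators on the cube}

The monomials $x_S$ are an orthonormal basis for the uniform measure on
$\{\pm1\}^n$. \emph{Level} $l$ is the span $\cF_l$ of those with $|S|=l$. Put
$C_ix_S=x_{S\cup\{i\}}$ if $i\notin S$, and $C_ix_S=0$ otherwise. Multiplication by
$x_i$ is $X_i=C_i+C_i^\top$. Operators attached to different coordinates commute,
and $\sum_iC_iC_i^\top$ equals $l$ on level $l$. For $I\in[n]^r$, let $C_I$ and $X_I$
be the corresponding products. Define
\[
Y_u=n^{-r/2}\sum_Ig_{u,I}X_I,\qquad b_u=n^{-r/2}\sum_Ig_{u,I}C_I,\qquad
e_u=Y_u-b_u-b_u^\top,\qquad q_u=\frac{b_u^s}{\sqrt{s!}}.
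\]
Thus $Y_u$ is multiplication by $y_u$, and $q_u$ is the part of multiplication by
$\rho_u$ that raises the level by $\tau$. The $b_u$ commute. We write $\|\cdot\|_K$
for the operator norm on inputs from $\cF_{\le K}$.

\begin{definition}[Ideal and harmonic space]
For a set $A$ of equations, let
\[
\cI_K(A)=\operatorname{span}\{\rho_uf:u\in A,\ f\in\cF_{\le K-\tau}\},\quad
\cN(A)=\sum_{u\in A}q_uq_u^\top,\quad H_l(A)=\cF_l\cap\ker\cN(A).
\]
Let $H_{\le K}=\bigoplus_{l\le K}H_l$, and let $\Pi(A)$ be the orthogonal projection
onto $\ker\cN(A)$.
\end{definition}

The orthogonal complement of $H_l$ in $\cF_l$ consists of the level-$l$ parts of
elements of $\cI_l$. By induction on $K$,
\begin{equation}\label{eq:span}
\cF_{\le K}=H_{\le K}(A)+\cI_K(A).
\end{equation}

\subsection{Pseudo-calibration and grouped shapes}

Let $\nu$ be the Gauss--Hermite quadrature measure on the $s$ zeros of $h_s$. It is
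symmetric and agrees with $N(0,1)$ on polynomials of degree less than $2s$. Put
$c_p=\int h_p\,d\nu$ for $p\ge1$. Then $c_p=0$ if $p$ is odd or $p<2s$, and
$|c_p|\le C$ by Cram\'er's inequality $|h_p(y)|\le2e^{y^2/4}$. Define
\[
\ell_P=1+\sum_{p=2s}^Pc_ph_p,\qquad
E_A^P[f]=\E_x\Big[f(x)\prod_{u\in A}\ell_P(y_u(x))\Big].
\]
Let $M_P(A)$ be the moment matrix of $E_A^P$, with entries $E_A^P[x_Sx_{S'}]$.

We record two identities. For $j\le P-s$,
\begin{equation}\label{eq:kill}
\langle h_s\ell_P,h_j\rangle_{N(0,1)}=\int h_sh_j\,d\nu=0.
\end{equation}
With $\omega=\langle x,x'\rangle/n$, and for $t\ge1$,
\begin{equation}\label{eq:mehler}
\E_{g_u}\big[h_p(y_u(x))h_{p'}(y_u(x'))\big]=\delta_{pp'}\omega^{rp},\qquad
\E_{x,x'}|\omega|^t\le(t/n)^{t/2}.
\end{equation}

\begin{definition}[Grouped shapes]
For a matrix-valued function $F$ of a set of equations, put
\[
F^B=\sum_{A\subseteq B}(-1)^{|B\setminus A|}F(A),\qquad
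F^{(j)}(R)=\sum_{B\subseteq R,\,|B|=j}F^B,\qquad
F_{\le J}(R)=\sum_{j\le J}F^{(j)}(R).
\]
We say $F$ has \emph{order} at most $d$ if $F^B=0$ for $|B|>d$.
\end{definition}

The function $F_{\le J}$ depends only on the values of $F$ on sets of size at most
$J$, and it agrees with $F$ on those sets. For example, $M_P^{(j)}([m])$ is the sum
of all graph matrices in the pseudo-calibrated moment matrix that have exactly $j$
equation vertices.

\subsection{One step of the factorization}

This subsection is informal. Suppose that $M(A)=U^\top\Lambda U$, with $U$ block
triangular and $\Lambda$ block diagonal. In the basis of orthogonal polynomials,
multiplication by $x_i$ either raises the level by one (a fresh step, $F$) or lowers
it by one (a return step, $R$). This is the classical three-term recurrence
\cite{DX14}. Both kinds of step are determined by $\Lambda$ alone, so the large
entries of $U$ play no part.

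A new equation changes the matrix by words of at least $2\tau$ steps with independent
randomness. In the variance, each step carries a factor $1/n$. An $F$ step wins this
factor back, because its index is free, and an $R$ step does not. At least half of
the steps of a word that comes back to its level are $R$ steps. So one equation has
block value $n^{-\tau}$, and $n^\tau$ equations change $\Lambda$ by about $1$.

The catch is that level $l$ depends on levels above $l$. We therefore induct on the
number $j$ of equations in a group. Each step lowers $j$, so only finitely many
levels are involved.

\section{Matrix norm bounds: the cost of new indices}\label{sec:count}

\subsection{Walks and clusters}

A \emph{letter} is one of $b_u,b_u^\top,e_u$. Each has the form
$n^{-r/2}\sum_Ig_{u,I}Z_I$, where $Z_I$ acts only on the coordinates in $I$ and sends
each monomial to a monomial or to $0$. Consider a product of $t$ letters and any
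projections onto levels. Its expected trace over $\cF_{\le K}$ is a sum over
\emph{walks}: a starting set $S_0$ and a \emph{label} $(u,I)$ for each letter. Only
walks in which every label has even multiplicity contribute.

The \emph{deficit} of such a walk is $rt/2$ minus the number of distinct indices it
uses outside $S_0$. Read the letters in any order. A label of multiplicity $\mu$ that
brings $v$ new indices when first read adds $r\mu/2-v\ge0$ to the deficit. If
$v\le r-1$, it adds at least $\mu/2$.

\begin{lemma}[Counting walks]\label{lem:walk}
Walks of deficit at least $w$ contribute at most $(n+1)^K(K+t)^{Ct}n^{-w}$ in total
absolute value.
\end{lemma}
\begin{proof}
There are at most $(n+1)^K$ starting sets. Each of the $rt$ index slots is new or
repeats one of at most $K+rt$ known indices. At most $rt/2-w$ slots are new, each with
$n$ possible values. A walk has weight at most $n^{-rt/2}t^{t/2}$.
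\end{proof}

We shall use the following observation twice.
\begin{equation}\label{eq:pairs}
\parbox{0.85\textwidth}{If a walk has $z$ disjoint pairs of letters, each pair carrying
two different labels that share an index, then its deficit is at least $z/2$.}
\end{equation}
Indeed, in each pair, the label that is first read later brings at most $r-1$ new
indices. Such labels have total multiplicity at least $z$.

\begin{definition}[Cluster]
A cluster of length $1$ is a letter $e_u$. A cluster of length $j\ge2$ is a nested
commutator $[z_1,[z_2,\dots,[z_{j-1},z_j]\dots]]$ of letters, except that
$\pm[b_u^\top,b_u]$ is replaced by $\pm([b_u^\top,b_u]-I)$.
\end{definition}

\begin{lemma}[Clusters are small]\label{lem:cluster}
Let $|A|\le n^\tau$. With probability $1-\exp(-n^\gamma)$, the following hold for all
$K,j\le n^\gamma$ and all equations in $A$. We have $|g_u|\le2n^{r/2}$ and
$\|b_u\|_K,\|b_u^\top\|_K\le2(K+r)^{r/2}$, and every cluster $Z$ of length $j$ has
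$\|Z\|_K\le n^{-j/7}$.
\end{lemma}
\begin{proof}
By Gaussian concentration we may assume that $|g_u|^2=(1\pm n^{-0.4})n^r$ and
$g_{u,I}^2\le n^{0.1}$ for all $u,I$. The block row $(C_1,\dots,C_n)$ has norm
$\sqrt l$ as a map into level $l$. This gives the bounds on $b_u$ and $b_u^\top$.

For a cluster $Z$ of length $j$, let $Z_K$ be its restriction to $\cF_{\le K}$, and
expand $\E\tr(Z_K^\top Z_K)^p$ into walks with $t=2pj$ letters.
\begin{enumerate}
\item Let $Z=e_u$. The operator $X_I-C_I-C_I^\top$ kills $x_S$ unless $I$ has a
repeated entry or meets $S$. Read in the order of application, every label brings at
most $r-1$ new indices. The deficit is at least $t/2$.
\item Let $Z=[b_u^\top,b_v]-\delta_{uv}I$. Only pairs of tuples that share an index
survive in the commutator. The terms with equal labels sum to the diagonal operator
$\delta_{uv}n^{-r}\sum_Ig_{u,I}^2[C_I^\top,C_I]$, which is
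$\delta_{uv}I+O(n^{-0.4})$ on $\cF_{\le K}$. For the sum of the remaining terms,
\eqref{eq:pairs} gives deficit at least $t/4$.
\item Let $j\ge3$. A term vanishes unless the tuple of each $z_i$, $i<j$, meets a
tuple further inside the commutator. Read each of the $2p$ clusters from the inside
out. There are at most $t/2$ labels, so at most $(r-1)t/2+2p$ indices are new. The
deficit is at least $t/2-2p\ge t/6$.
\end{enumerate}
Take $p=\lceil n^{2\gamma}\rceil$ with $\gamma$ small. Lemma~\ref{lem:walk}, Markov's
inequality and a union bound over at most $(3n^\tau)^j$ clusters of length $j$ give the
claim in these cases. In the first case they give $\|e_u\|_{K+r}\le n^{-0.4}$. This
also covers the remaining clusters of length $2$, which are zero or contain an $e_u$.
\end{proof}

\subsection{The ideal is well conditioned}

\begin{lemma}\label{lem:ideal}
Let $|A|\le n^{\tau-\varepsilon}$ and $K\le n^{\gamma\varepsilon}$. With probability
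$1-\exp(-n^{\gamma\varepsilon})$:
\begin{enumerate}
\item[(a)] the nonzero eigenvalues of $\cN(A)$ on $\cF_{\le K}$ are at least $c$;
\item[(b)] every functional $E$ on $\cF_{\le K}$ with $|E[\rho_ux_S]|\le\eta$ for all
$u\in A$ and $|S|\le K-\tau$ has norm at most $n^{CK}\eta$ on $\cI_K(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $l\le K$ and use the Koszul complex of the $q_u$. For $f\in\cF_l^A$ put
$\partial_1f=\sum_uq_uf_u$. For an antisymmetric array $z_{uv}\in\cF_{l-\tau}$, normed
by summing over $u<v$, put $(\partial_2z)_u=\sum_vq_vz_{uv}$. Then
$\partial_1\partial_2=0$. The operator
$\partial_1^\top\partial_1+\partial_2\partial_2^\top$ has diagonal blocks
$q_u^\top q_u+\sum_{v\ne u}q_vq_v^\top$ and off-diagonal blocks
$O_{uv}=[q_u^\top,q_v]$. Lemma~\ref{lem:cluster} gives
$b_u^\top b_u\succeq[b_u^\top,b_u]\succeq1-o(1)$. So the diagonal blocks are at least
$(1-o(1))/s!$.

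Expand $\E\tr O^{2p}$ as a sum of terms $\E\tr(O_{u_0u_1}\cdots O_{u_{2p-1}u_0})$.
Consider a term with $j$ distinct equations. We bound it in two ways.
\begin{enumerate}
\item In the order of application, each equation $u\ne u_0$ first appears through
$q_u^\top$. This uses $s$ distinct labels, all inside the current set. The deficit is
therefore at least $\tau(j-1)$.
\item Each $O_{uv}$ is a combination of $s^2$ words containing $[b_u^\top,b_v]$, with
$u\ne v$. By \eqref{eq:pairs}, the deficit in this expansion is at least $p$.
\end{enumerate}
At most $n^{(\tau-\varepsilon)j}(2p)^{2p}$ terms have $j$ distinct equations, and
$(\tau-\varepsilon)j-\max\{\tau(j-1),p\}\le\tau-\varepsilon p/\tau$. By
Lemma~\ref{lem:walk},
\[
\E\tr O^{2p}\le(n+1)^{K+\tau}\big((K+p)^Cn^{-\varepsilon/\tau}\big)^p.
\]
Taking $p=\lceil n^{2\gamma\varepsilon}\rceil$ gives $\|O\|=o(1)$ with the stated
probability. Hence
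$\partial_1^\top\partial_1+\partial_2\partial_2^\top\succeq c$. It follows that
$\ker\partial_1=\operatorname{im}\partial_2$ and that the nonzero eigenvalues of
$\cN=\partial_1\partial_1^\top$ are at least $c$. This proves (a).

For (b), let $w=\sum_u\rho_uf_u\in\cI_K$, and let $f^*$ be the level-$(K-\tau)$ part
of $f$. Then $\partial_1f^*$ is the level-$K$ part of $w$. So
$f^*=f'+\partial_2z$ with $\|f'\|\le C\|w\|$. Subtract from $w$ the identity
$\sum_{u,v}\rho_u\rho_vz_{uv}=0$. This shows that $w-\sum_u\rho_uf_u'$ lies in
$\cI_{K-1}$. Its norm is at most $n^C\|w\|$, since $\sup|\rho_u|\le n^C$. By
induction, $w$ is a combination of the functions $\rho_ux_S$ whose coefficients have
total absolute value at most $n^{CK}\|w\|$.
\end{proof}

When $|A|\le\sqrt n$, we always apply this lemma with $\varepsilon=1/2$.

\subsection{Few equations}

The next lemma plays the role of the removal of ``spider'' shapes in \cite{GJJPR20}.

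\begin{lemma}\label{lem:few}
Let $|A|,K,P\le n^\gamma$. With probability $1-\exp(-n^\gamma)$,
$\|\Pi(A)(M_P(A)-I)\Pi(A)\|\le n^{-c}$ on $\cF_{\le K}$.
\end{lemma}
\begin{proof}
Take $\gamma$ so small that Lemma~\ref{lem:cluster} covers levels and lengths up to
$K+r|A|P$. Let $(z_u)_{u\in A}$ be formal commuting variables. Put $b=\sum z_ub_u$,
$Y=\sum z_uY_u$ and $|z|^2=\sum z_u^2$. The coefficient of $z^{\mathbf p}$ in
$G=\exp(Y-|z|^2/2)$ is $\prod_uh_{p_u}(Y_u)/\sqrt{p_u!}$. Define
\[
W(t)=e^{-tb}\,e^{tY-t^2|z|^2/2}\,e^{-tb^\top},\qquad
\zeta(t)=e^{-t\ad b}Y-b-b^\top-t|z|^2.
\]
Differentiation gives $W'=[b^\top,W]+\zeta W$. Hence
$\widehat W(t)=e^{(1-t)\ad b^\top}W(t)$ satisfies
$\widehat W'=\widehat\zeta\,\widehat W$ and $\widehat W(0)=I$, where
$\widehat\zeta(t)=e^{(1-t)\ad b^\top}\zeta(t)$.

For $0\le t\le1$, the part of $\widehat\zeta(t)$ of degree $j$ in $z$ is a
combination of clusters of length $j$, with coefficients of total absolute value at
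most $(C|A|)^j$. The subtracted terms $b+b^\top+t|z|^2$ are exactly those that are
not clusters. Solve the differential equation by iteration. This shows that the
coefficient of $z^{\beta}$ in $W(1)=\widehat W(1)$ has norm at most
$(C|A|n^{-1/7})^{|\beta|}$.

Now $\Pi G\Pi=\Pi e^bW(1)e^{b^\top}\Pi$ and $\Pi b_u^s=0$. So each outer exponential
supplies at most $s-1$ powers of each $z_u$. Suppose every $p_u$ is $0$ or lies in
$[2s,P]$. Then $W(1)$ supplies at least $\sum_{u:p_u>0}(p_u-2s+2)\ge|\mathbf p|/s$ of
the degree of $z^{\mathbf p}$. Therefore
\[
\Big\|\Pi\prod_uh_{p_u}(Y_u)\,\Pi\Big\|\le\big((2K|A|P)^Cn^{-1/(7s)}\big)^{|\mathbf p|}.
\]
The matrix $M_P(A)-I$ is a sum of such terms with $\mathbf p\neq0$ and coefficients
at most $C^{|\mathbf p|}$. At most $|A|^j$ of them have $|\mathbf p|=j$. Summing gives
the lemma when $\gamma$ is small.
\end{proof}

\section{Matrix norm bounds: block values for grouped shapes}\label{sec:block}

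In this section all levels, all truncation degrees and all sizes $|A|$ are constants,
and $n\to\infty$. Put $N=n^\tau$, and let $g_1,\dots,g_N$ be independent.

For a random matrix, $X\prec t$ means $(\E\|X\|^q)^{1/q}=O(n^\eta t)$ for all fixed
$q$ and $\eta>0$. Bounds on families are always uniform. This relation is compatible
with finite sums and products, with averages, and with maxima over polynomially many
terms. For quantities that are $\prec n^{O(1)}$, events of probability
$n^{-\omega(1)}$ may be ignored.

We quote two standard inequalities. In both, dimensions and numbers of terms are
polynomial in $n$.

\begin{fact}[Iterated Khintchine inequality \cite{HP93,BLNvH25}]\label{fact:chaos}
Let $g$ be a standard Gaussian vector and $B_{\alpha_1\dots\alpha_p}$ fixed matrices. A
\emph{flattening} is the block matrix obtained by adjoining each $\alpha_i$ to the row
index or to the column index. If all flattenings have norm at most $\sigma$, then the
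Wick polynomial
$\sum{:}g_{\alpha_1}\cdots g_{\alpha_p}{:}\,B_{\alpha_1\dots\alpha_p}$ is
$\prec\sigma$.
\end{fact}

The cited form has $p$ independent copies $g^{(i)}$. Conditioning on
$g=p^{-1/2}\sum_ig^{(i)}$ turns it into $p^{-p/2}$ times the Wick polynomial, so the
form above follows from Jensen's inequality.

\begin{fact}[Noncommutative Burkholder inequality \cite{JX03}]\label{fact:mart}
Let $d_u$ be matrix martingale differences with $d_u\prec1$. If
$\sum_u\E_{u-1}d_u^\top d_u\prec1$ and $\sum_u\E_{u-1}d_ud_u^\top\prec1$, then
$\sum_ud_u\prec1$.
\end{fact}

This is the Schatten-$q$ inequality of \cite{JX03}, applied with $q$ an arbitrarily
large constant.

\subsection{Exact factorization for a bounded set of equations}

Fix a top level $K$ and a much larger truncation degree $P_\infty$. By
\eqref{eq:kill}, \eqref{eq:mehler} and Gaussian hypercontractivity,
$E_A^{P_\infty}[\rho_ux_S]\prec n^{-(P_\infty-s)/4}$ for $u\in A$. For the same
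reasons, if $P\le P_\infty$, then
\begin{equation}\label{eq:tail}
\text{replacing any factors $\ell_{P_\infty}$ by $\ell_P$ changes
$E_A^{P_\infty}[x_S]$ by }\prec n^{-P/4}.
\end{equation}

Let $E_A^\natural$ be the composition of $E_A^{P_\infty}$ with the orthogonal
projection of $\cF_{\le2K}$ onto $\cI_{2K}(A)^\perp$. Let $M^\natural(A)$ be its moment
matrix on $\cF_{\le K}$. By Lemma~\ref{lem:ideal}(b),
\begin{equation}\label{eq:natural}
E_A^\natural-E_A^{P_\infty}\prec n^{CK-P_\infty/4}.
\end{equation}
The matrix $M^\natural(A)$ vanishes on $\cI_K(A)$. By Lemma~\ref{lem:few}, its
quadratic form is within $n^{-c}$ of the identity on $H_{\le K}(A)$, outside an event of
probability $n^{-\omega(1)}$. On that event we redefine $E_A^\natural=\E_x$. By
\eqref{eq:span}, $M^\natural(A)$ is then always positive semidefinite (PSD). It depends
only on $(g_u)_{u\in A}$, and it is $\prec1$ by Lemma~\ref{lem:cluster}. Also
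$E_A^\natural$ vanishes on odd functions, because $\ell_P$ is even and the ideal is
invariant under $x\mapsto-x$.

Any PSD matrix $Z$ on $\cF_{\le K}$ factors as $U_Z^\top\Lambda_ZU_Z$ by block
elimination. For $l\le l'$ put
\begin{equation}\label{eq:elim}
T_{ll'}=Z_{ll'}-\sum_{i<l}T_{il}^\top T_{ii}^+T_{il'},\qquad
(\Lambda_Z)_{ll}=T_{ll},\qquad(U_Z)_{ll'}=T_{ll}^+T_{ll'}\quad(l<l').
\end{equation}
Here $+$ denotes the pseudo-inverse, $\Lambda_Z$ is block diagonal, and $U_Z$ is block
upper triangular with identity diagonal blocks. Set
$U(\emptyset)=\Lambda(\emptyset)=I$. For $u>\max A$, write $A+u=A\cup\{u\}$ and define
\[
Z=U(A)^{-\top}M^\natural(A+u)U(A)^{-1},\qquad\Lambda(A+u)=\Lambda_Z,\qquad
U(A+u)=U_ZU(A).
\]
Then $M^\natural(A)=U(A)^\top\Lambda(A)U(A)$, and $U(A)$ preserves the parity of
levels.

For $f\in\cF_l$, the value $f^\top\Lambda(A)f$ is the minimum of
$E_A^\natural[(f+f')^2]$ over $f'\in\cF_{\le l-1}$. Off the exceptional event, it is $0$
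when $f\perp H_l$. When $f\in H_l$ we may take $f'\in H_{\le l-1}$, by \eqref{eq:span}.
Hence:
\begin{equation}\label{eq:nearproj}
\parbox{0.85\textwidth}{the nonzero eigenvalues of $\Lambda(A)$ lie within $n^{-c}$ of
$1$, and off the exceptional event its range is $H_{\le K}(A)$.}
\end{equation}
In particular $\Lambda(A)$, $U(A)$ and $U(A)^{-1}$ are all $\prec1$.

\subsection{The step formula}

Fix $P$ and a univariate polynomial $\pi$. For any block diagonal $\Gamma$, let
\[
\cJ_i=\underbrace{C_i}_{F\text{ step}}+
\underbrace{\pi(\Gamma)C_i^\top\Gamma}_{R\text{ step}},\qquad
\cJ_I=\cJ_{i_1}\cdots\cJ_{i_r},
\]
\[
D(\Gamma,g)=\sum_{p=2s}^P\frac{c_p\,n^{-rp/2}}{\sqrt{p!}}
\sum_{I_1,\dots,I_p}{:}g_{I_1}\cdots g_{I_p}{:}\ \Gamma\cJ_{I_1}\cdots\cJ_{I_p}.
\]
Run \eqref{eq:elim} on levels at most $k$, with $Z=\Gamma+D(\Gamma,g)$ and with
$\pi(T_{ii})$ in place of $T_{ii}^+$. Call the two outputs $\Gamma+\Psi(\Gamma,g)$ and
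$I+\Phi(\Gamma,g)$. Then $\Psi$ and $\Phi$ are polynomials of bounded degree in the
blocks of $\Gamma$ on levels at most $k+rP$. The matrix $\Phi$ is strictly block upper
triangular.

\begin{lemma}[Step formula]\label{lem:step}
Given $k$ and $a$, there are $P$ and $\pi$ such that, for $K\ge k+rP+2$ and $P_\infty$
large, on levels at most $k$,
\[
\Lambda(A+u)-\Lambda(A)-\Psi(\Lambda(A),g_u)\prec n^{-a},\qquad
U(A+u)-\big(I+\Phi(\Lambda(A),g_u)\big)U(A)\prec n^{-a}.
\]
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda(A)$, $U=U(A)$ and $\widehat X_i=UX_iU^{-1}$. Multiplication by
$x_i$ is self-adjoint for $E_A^\natural$. So
$\Lambda\widehat X_i=\widehat X_i^\top\Lambda$ on levels below $K$. It follows that
$\widehat X_i$ maps $\ker\Lambda\cap\cF_{\le K-2}$ into $\ker\Lambda$.

The operator $\widehat X_i$ raises the level by at most one, and its raising part is
$C_i$. Its diagonal blocks vanish by parity. Self-adjointness then determines the
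remaining blocks of $\Lambda\widehat X_i$:
\[
\Lambda\widehat X_i=\Lambda C_i+C_i^\top\Lambda=\Lambda\cJ_i^*,\qquad
\cJ_i^*:=C_i+\Lambda^+C_i^\top\Lambda.
\]
The second equality holds because the first puts the range of $C_i^\top\Lambda$ inside
the range of $\Lambda$. Since each $\widehat X_i$ preserves $\ker\Lambda$, we may
replace the factors of a word one at a time, starting from the right. On the levels in
question this gives
\begin{equation}\label{eq:word}
\Lambda\widehat X_{i_1}\cdots\widehat X_{i_t}=\Lambda\cJ^*_{i_1}\cdots\cJ^*_{i_t}
\qquad(t\le rP).
\end{equation}

Take $P\ge4(a+k)+2s$. By \eqref{eq:tail} and \eqref{eq:natural}, $M^\natural(A+u)$ agrees
on $\cF_{\le k}$ with the form $E_A^\natural[ff'\ell_P(y_u)]$ up to $\prec n^{-a}$. Since
$|x^{\otimes r}|^2=n^r$ on the cube,
\[
h_p(y_u)=\frac{n^{-rp/2}}{\sqrt{p!}}\sum_{I_1,\dots,I_p}
{:}g_{u,I_1}\cdots g_{u,I_p}{:}\ x_{I_1}\cdots x_{I_p}.
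\]
By \eqref{eq:word}, the matrix $Z$ equals $\Lambda+D(\Lambda,g_u)$ up to
$\prec n^{-a}$, provided that $\pi(\Lambda)$ is read as $\Lambda^+$.

Finally take $\pi(z)=z\sum_{i<i_0}(i+1)(1-z)^i$. By \eqref{eq:nearproj}, for large
$i_0$ it approximates the pseudo-inverses of $\Lambda(A)$ and $\Lambda(A+u)$ to within
any prescribed power of $n^{-1}$. The elimination has boundedly many steps and all of
its inputs are $\prec1$. So the errors remain $\prec n^{-a}$.
\end{proof}

\subsection{The block value of a step}

The next two lemmas hold for arbitrary bounded $\Gamma$. They need no positivity.

\begin{lemma}[Block value]\label{lem:value}
Let $\Gamma\prec1$ be independent of $g$, let $D=D(\Gamma,g)$, and let
$l\le l'\le k$. Then
\[
\E_gD=0,\qquad D_{ll'}\prec1,\qquad\E_gD_{ll'}^\top D_{ll'}\prec N^{-1},\qquad
\E_gD_{ll}D_{ll}^\top\prec N^{-1}.
\]
\end{lemma}
\begin{proof}
Wick polynomials have mean zero. For the other claims, condition on $\Gamma$. Fix $p$
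and a label $F$ or $R$ for each of the $rp$ steps; there are boundedly many choices.

A flattening of the resulting word is a composition of maps, one for each step, each
tensored with an identity. A step $Z_i$ costs $\|\sum_iZ_i^\top Z_i\|^{1/2}$ if $i$ is
a row index, and $\|\sum_iZ_iZ_i^\top\|^{1/2}$ if $i$ is a column index. Up to fixed
powers of $1+\|\Gamma\|$ and constants, the costs are
\[
\begin{array}{c|cc}&\text{row}&\text{column}\\\hline
F&\sqrt n&1\\ R&1&\sqrt n\end{array}
\]
Every flattening thus costs at most $n^{rp/2}$. Fact~\ref{fact:chaos} gives
$D_{ll'}\prec1$.

A Wick polynomial $X$ with coefficients $B_\alpha$ satisfies
$\E X^\top X\preceq p!\sum_\alpha B_\alpha^\top B_\alpha$. This sum corresponds to the
flattening with all indices on the row side. So the word has conditional variance
$\prec n^{-rp}n^{\#F}=n^{-\#R}$. It leads from level $l'$ to level $l\le l'$, so
$\#R\ge rp/2\ge\tau$. Symmetrically, its variance on the other side is
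$\prec n^{-\#F}$, and $\#F=rp/2\ge\tau$ when $l=l'$.
\end{proof}

Let $\Xi$ act on level $l$ as the scalar $N^l$.

\begin{lemma}[Summing the steps]\label{lem:sum}
Let $\Gamma_u\prec1$ and $G_u\prec1$ depend only on $g_1,\dots,g_{u-1}$. For every
$R\subseteq[N]$,
\[
\sum_{u\in R}\Psi(\Gamma_u,g_u)\prec1,\qquad
\sum_{u\in R}\Xi\,\Phi(\Gamma_u,g_u)\,\Xi^{-1}G_u\prec1.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:value}, $\Phi(\Gamma_u,g_u)\prec1$. It strictly lowers the level, so
each term of the second sum is $\prec1/N$.

For the first sum, write $D^u=D(\Gamma_u,g_u)$. By induction in \eqref{eq:elim}, each
$T_{il}$ with $i<l$ is a sum of products ending on the right in a block $D^u_{i'l}$ with
$i'<l$. Hence
\[
\Psi(\Gamma_u,g_u)_{ll}=D^u_{ll}+\sum_{i,i'<l}(D^u_{il})^\top\Theta^u_{ii'}D^u_{i'l}
\qquad\text{with }\Theta^u_{ii'}\prec1.
\]
Fact~\ref{fact:mart} and Lemma~\ref{lem:value} give $\sum_uD^u_{ll}\prec1$.

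Let $\mathbf D_i$ be the block column formed by the $D^u_{il}$, $u\in R$. Revealing its
blocks in order gives a martingale. One of its variances is
$\sum_u\E_{u-1}(D_{il}^u)^\top D_{il}^u\prec1$. The other is block diagonal with blocks
$\prec1$. So $\mathbf D_i\prec1$. For fixed $i,i'$, the sum over $u$ of the last term in
the display has norm at most
$\|\mathbf D_i\|\|\mathbf D_{i'}\|\max_u\|\Theta^u_{ii'}\|\prec1$.
\end{proof}

\subsection{Wrapping up the bound for grouped shapes}

\begin{definition}
A set function $F$ is \emph{$J$-tame} if $F^{(j)}(R)\prec1$ for all $j\le J$, uniformly
over $R\subseteq[N]$.
\end{definition}

If $F(A)\prec N^{-J}$ for $|A|\le J$, then $F$ is $J$-tame. Let $R_\theta$ keep each
element of $R$ independently with probability $\theta$. Averaging over this choice only,
$\E\,G(R_\theta)=\sum_j\theta^jG^{(j)}(R)$. If $G$ has order at most $d$, interpolation
gives
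\begin{equation}\label{eq:thin}
G^{(j)}(R)=\sum_{i=0}^d\alpha_{ij}\,\E\,G(R_{i/d}),
\end{equation}
where the $\alpha_{ij}$ depend only on $d$. Applying this to $G=F_{\le J}F'_{\le J}$
shows that products of $J$-tame functions are $J$-tame.

\begin{proposition}[The factors are tame]\label{prop:tame}
Fix $J$ and $k$. If $K$ and then $P_\infty$ are large enough, the restrictions of
$\Lambda$ and $\widehat U=\Xi U\Xi^{-1}$ to $\cF_{\le k}$ are $J$-tame.
\end{proposition}
\begin{proof}
We induct on $J$, for all $k$ at once. The case $J=0$ is trivial. For $J\ge1$, apply
Lemma~\ref{lem:step} with $a=\tau J$. Assume the claim for $J-1$ up to level $k+rP$.

If $u>\max B$, then $\Lambda^{B+u}$ is the $B$-coefficient of the function
$A\mapsto\Lambda(A+u)-\Lambda(A)$. Sort the $J$-subsets of $R$ by their largest element.
There are at most $N^J$ of them, so up to an error $\prec1$,
\[
\Lambda^{(J)}(R)=\sum_{u\in R}G_u^{(J-1)}(R\cap[u-1]),\qquad
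G_u(A):=\Psi(\Lambda_{\le J-1}(A),g_u).
\]
The functions $G_u$ have order at most a common constant $d$. By \eqref{eq:thin}, the
right side is a fixed linear combination of averages of sums
\[
\sum_{u\in R}\Psi\big(\Lambda_{\le J-1}(R'\cap[u-1]),g_u\big),\qquad R'\subseteq R,
\]
where $R'$ is independent of the $g_u$. For fixed $R'$, the first argument of $\Psi$
depends only on $g_1,\dots,g_{u-1}$, and it is $\prec1$ by induction.
Lemma~\ref{lem:sum} gives $\Lambda^{(J)}(R)\prec1$.

For $\widehat U$, repeat this with
$G_u(A)=\Xi\,\Phi(\Lambda_{\le J-1}(A),g_u)\,\Xi^{-1}\widehat U_{\le J-1}(A)$ and the
second bound of Lemma~\ref{lem:sum}. The error in Lemma~\ref{lem:step} is block upper
triangular, so conjugation by $\Xi$ enlarges none of its blocks.
\end{proof}

\section{Constructing the moment matrix}\label{sec:construct}

Return to the setting of Theorem~\ref{thm:main}, with $c_0$ sufficiently small. Set
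\[
k=\lfloor n^{c_0\varepsilon}\rfloor,\qquad J=k^2,\qquad P=k^3.
\]
Put $\lambda_B=\prod_{u\in B}(\ell_P(y_u)-1)$, and define on $\cF_{\le2k}$
\[
E[f]=\sum_{B\subseteq[m],\,|B|\le J}\E_x[f\lambda_B].
\]
From now on $M(A)$ means $M_P(A)$ on $\cF_{\le k}$. The moment matrix of $E$ is
$M_{\le J}([m])$. As in \cite{GJJPR20}, we enforce the equations by projection. Let $E^*$
be the composition of $E$ with the orthogonal projection onto $\cI_{2k}([m])^\perp$, and
let $\mathbf M$ be the moment matrix of $E^*$.

\begin{lemma}[All conditions except positivity]\label{lem:rest}
The functional $E^*$ satisfies all the equations. With probability $1-o(1)$,
$E^*[1]=1+o(1)$ and $\|\mathbf M-M_{\le J}([m])\|\le n^{-\varepsilon J/6}$.
\end{lemma}
\begin{proof}
The first claim holds by construction. By \eqref{eq:mehler}, terms with different $B$
are orthogonal in $L^2(g)$, and
$|\E_g\lambda_B(x)\lambda_B(x')|\le(CP\omega^{2\tau})^{|B|}$. For $1\le j\le J$,
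\begin{equation}\label{eq:level}
m^j\,\E(CP\omega^{2\tau})^j\le(k^Cn^{-\varepsilon})^j.
\end{equation}
Hence $\E(E[1]-1)^2=o(1)$.

For $u\in[m]$, pair each $B\not\ni u$ with $B+u$. This gives
\[
E[\rho_ux_S]=\sum_{B\not\ni u,\,|B|<J}\E_x\big[x_S\,(h_s\ell_P)(y_u)\,\lambda_B\big]
+\sum_{B\not\ni u,\,|B|=J}\E_x\big[x_S\rho_u\lambda_B\big].
\]
By \eqref{eq:level}, the second sum has second moment at most
$(k^Cn^{-\varepsilon})^J$. The polynomial $h_s\ell_P$ has Gaussian norm at most $P^C$.
By \eqref{eq:kill}, it has no Hermite components of degree at most $P-s$. So the first
sum has second moment at most
\[
J(CPm)^JP^C\,\E|\omega|^{P-s}\le n^{-J}.
\]
By Chebyshev's inequality and a union bound, with high probability
$|E[\rho_ux_S]|\le n^{-\varepsilon J/5}$ for all $u$ and all $|S|\le2k-\tau$.
Lemma~\ref{lem:ideal}(b) now gives $\|E^*-E\|\le n^{Ck-\varepsilon J/5}$. Both claims
follow, since $J=k^2$ and $k\to\infty$.
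\end{proof}

\section{PSDness from the Norm Bounds}\label{sec:psd}

\subsection{The main proposition}

\begin{proposition}[Change of basis]\label{prop:basis}
With probability $1-o(1)$, there is a matrix $\mathbf V$ on $\cF_{\le k}$ such that
$\|\mathbf V\|^2\le n^{\varepsilon J/50}$ and
\[
h^\top\mathbf V^\top M_{\le J}([m])\mathbf Vh\ge\tfrac12|h|^2\qquad
\text{for all }h\in H_{\le k}([m]).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:basis} and Lemma~\ref{lem:rest}, the form
$\mathbf V^\top\mathbf M\mathbf V$ is positive definite on $H=H_{\le k}([m])$. So
$\mathbf M$ has at least $\dim H$ positive eigenvalues. Its kernel contains
$\cI_k([m])$, so by \eqref{eq:span} its rank is at most $\dim H$. Hence
$\mathbf M\succeq0$. Take $\pE=E^*/E^*[1]$.
\end{proof}

\subsection{A polynomial change of basis}

Put $L=k^{\tau+3}$ and $d=k^{\tau+12}$. On $\cF_{\le k}$, define
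\[
\chi(z)=\Big(1-\frac zL\Big)\prod_{i=1}^L\Big(1-\frac zi\Big),\qquad
\tPi(A)=\chi(\cN(A))^d.
\]
For $z\in[j,j+1]$ and $0\le j<L$ we have $\prod_i|i-z|\le j!(L-j)!\le L!$. So
$|\chi(z)|\le1-z/L$ on $[0,L]$.

Next we expand block Cholesky factorization as a power series. For small symmetric $X$,
write $I+X=(I+T)^\top(I+T)$, where $I+T$ is block upper triangular with positive definite
diagonal blocks. Such a factorization is unique. It satisfies
$T=\operatorname{up}(X-T^\top T)$, where $\operatorname{up}$ keeps the blocks above the
diagonal and half of each diagonal block. This map has norm at most $k+1$.

Iterate the equation and bound the Catalan numbers by $4^i$. The part of $T$ of degree $i$
in $X$ then has norm at most $(4(k+1)^2\|X\|)^i$. The corresponding part of $(I+T)^{-1}$
has norm at most $(8(k+1)^2\|X\|)^i$. Let $\cV(X)$ be the sum of the parts of $(I+T)^{-1}$
of degree at most $d$. For $|A|\le J$ define
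\[
V(A)=\tPi(A)\,\cV\big(\tPi(A)(M(A)-I)\tPi(A)\big).
\]
For any set $R$, define
\[
F(R)=V_{\le J}(R)^\top M_{\le J}(R)V_{\le J}(R)-\tPi_{\le J}(R).
\]
We will take $\mathbf V=V_{\le J}([m])$.

The matrices $V(A)$, $M(A)$ and $\tPi(A)$ are polynomials of degree at most $k^C$ in the
letters and the level projections. Their coefficients depend on $k$ but not on $n$, and
have total absolute value at most $\exp(k^C)$. For the next two lemmas we freeze the large
integer $k$, together with $J,P,L,d$, and let the dimension $n$ vary.

\begin{lemma}[Sharp exponents]\label{lem:asym}
As $n\to\infty$ with $k$ fixed, $F(A)\prec n^{-\tau J}$ for $|A|\le J$. Moreover,
$F(R)$ and $V_{\le J}(R)$ are $\prec n^{6\tau k}$, uniformly over $R\subseteq[n^\tau]$.
\end{lemma}
\begin{proof}
Take $M^\natural,\Lambda,U$ from Proposition~\ref{prop:tame}, restricted to
$\cF_{\le k}$, and let $|A|\le J$. By \eqref{eq:tail} and \eqref{eq:natural},
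$M(A)-M^\natural(A)\prec n^{-\tau J}$.

We next compare $\tPi$ with $\Pi$. In $\cN\chi(\cN)$, move all letters $b_u^\top$ to the
right. By Lemma~\ref{lem:cluster}, $[b_u^\top,b_v]-\delta_{uv}I\prec n^{-2/7}$. So up to an
error $\prec n^{-2/7}$, we obtain the same normal form as for the operators $b_u=t_u$ and
$b_u^\top=\partial/\partial t_u$ on polynomials in variables $t_u$. There $\cN$ multiplies
$t^\alpha$ by $\sum_u\binom{\alpha_u}s$, which is an integer in $[0,L]$ when
$|\alpha|\le k$. Thus $\cN\chi(\cN)$ kills all polynomials of degree at most $k$, and every
term of its normal form has more than $k$ factors $b^\top$. Such terms vanish on
$\cF_{\le k}$. Hence $\cN\chi(\cN)\prec n^{-2/7}$. With Lemma~\ref{lem:ideal}(a), this
gives $\tPi-\Pi\prec n^{-2d/7}\le n^{-\tau J}$.

Put $\bar\Lambda=\Lambda+I-\Pi$ and $\bar U=\Pi U\Pi+I-\Pi$. Both commute with $\Pi$. By
\eqref{eq:nearproj}, off the exceptional event,
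\[
I+\Pi(M^\natural-I)\Pi=\bar U^\top\bar\Lambda\bar U.
\]
So $V^\natural=\Pi\bar U^{-1}\bar\Lambda^{-1/2}$ satisfies
$V^{\natural\top}M^\natural V^\natural=\Pi$. Since $\Pi(M^\natural-I)\Pi\prec n^{-c}$,
uniqueness of the Cholesky factor gives $V-V^\natural\prec n^{-\tau J}$. This proves the
first claim.

By \eqref{eq:nearproj}, $\Pi$ and $\bar\Lambda^{-1/2}$ are polynomials in $\Lambda$ up to
errors $\prec n^{-\tau J}$. So they are $J$-tame. They commute with $\Xi$, and
$\bar U^{-1}=\sum_{i\le k}(I-\bar U)^i$. Hence $\Xi V^\natural\Xi^{-1}$ is $J$-tame. It
follows that $N^{-k}V$, $N^{-2k}M$ and $\tPi$ are $J$-tame. This proves the second claim.
\end{proof}

\begin{lemma}[Uniform bound]\label{lem:unif}
For all $n\ge k^C$ and $t\le6J$, both $\E\|F([t])\|_{\mathrm F}^2$ and
$\E\|V_{\le J}([t])\|_{\mathrm F}^2$ are at most $n^{3k}k^{CJ}$.
\end{lemma}
\begin{proof}
Outside an event of probability $\exp(-n^\gamma)$, Lemmas~\ref{lem:cluster},
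\ref{lem:ideal} and~\ref{lem:few} hold for all $A\subseteq[t]$ with $|A|\le J$. The nonzero
eigenvalues of $\cN(A)$ then lie in $[c,L]$. Hence $\|\tPi\|\le1$ and
$\|\tPi-\Pi\|\le\exp(-ck^9)$. Also $\|M(A)\|\le k^{CJP}\le\exp(k^6)$. Therefore
$\|\tPi(M-I)\tPi\|\le1/(16(k+1)^2)$, and so $\|V(A)\|\le2$.

Each matrix in the statement is a signed sum of at most $C^J$ terms of the form $V(A_1)$,
$\tPi(A_1)$ or $V(A_1)^\top M(A_2)V(A_3)$. By \eqref{eq:mehler},
$\E\|M(A)\|_{\mathrm F}^2\le(n+1)^{2k}(CP)^J$. This bounds the contribution of the good
event.

On its complement, use the deterministic bound $\exp(k^C)(n+\max_u|g_u|)^{k^C}$ on both
norms. By Cauchy--Schwarz, the contribution is at most $1$ once $n$ exceeds a sufficiently
large fixed power of $k$.
\end{proof}

\subsection{From fixed degree to polynomial degree}

The constants hidden in Lemma~\ref{lem:asym} grow very quickly with $k$. The following
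device from \cite{CGTvH24} lets us discard them.

\begin{lemma}\label{lem:markov}
Let $f$ be a polynomial of degree at most $\Delta$ that is divisible by $z^w$. Let
$n_1\ge4\Delta^2$ be an integer, and suppose $|f(1/n)|\le B$ for all integers $n\ge n_1$.
Then $|f(1/n)|\le2B(2\Delta^2n_1/n)^w$ for all $n\ge n_1$.
\end{lemma}
\begin{proof}
On $[0,1/n_1]$, Markov's inequality for polynomials gives
$\sup|f'|\le2\Delta^2n_1\sup|f|$. Every point of this interval is within $n_1^{-2}$ of a
point $1/n$ with $n\ge n_1$. So $\sup|f|\le B+\frac12\sup|f|$. Now apply Markov's
inequality $w$ times and use Taylor's theorem at $0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:basis}]
The function $F$ has order at most $3J$, and the $g_u$ are identically distributed. So
\[
\varphi(m):=\E\|F([m])\|_{\mathrm F}^2=\sum_{i\le6J}\binom mi\beta_i(n),\qquad
\beta_i(n)=\sum_{t\le i}(-1)^{i-t}\binom it\varphi(t).
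\]
We check the hypotheses of Lemma~\ref{lem:markov} for $f_i(1/n)=n^{-14\tau k}\beta_i(n)$,
with $k$ frozen.

\emph{Polynomiality.} Consider the expected trace over $\cF_{\le k}$ of a product of $t$
letters and level projections. It vanishes for odd $t$. For even $t$, group the walks by
isomorphism type. A type with $v$ indices occurs a constant multiple of
$n(n-1)\cdots(n-v+1)$ times, and $v\le k+rt/2$. So the trace is $n^k$ times a polynomial in
$1/n$ of degree at most $k+rt/2$. Hence $f_i$ is a polynomial of degree at most $k^C$.

\emph{Boundedness.} By Lemma~\ref{lem:unif}, $|f_i(1/n)|\le k^{CJ}$ for all $n\ge k^C$.

\emph{Order of vanishing.} By Lemma~\ref{lem:asym}, $\varphi(m)=O(n^{14\tau k})$ uniformly
over $m\le N=n^\tau$. Averaging over $m\sim\operatorname{Bin}(N,\theta)$ gives the same
bound for $\sum_i\binom Ni\beta_i\theta^i$ on $[0,1]$, and hence for its coefficients. Thus
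$f_i(1/n)=O(n^{-\tau i})$. For $i\le J$, the first claim of Lemma~\ref{lem:asym} gives
$f_i(1/n)=O(n^{-\tau J})$. The implied constants may depend on $k$ in any way. In all cases
$f_i$ is divisible by $z^{\tau\max(i,J)}$.

Now apply Lemma~\ref{lem:markov} at the original $n$, for which
$k=\lfloor n^{c_0\varepsilon}\rfloor$. For $m\le n^{\tau-\varepsilon}$,
\[
\varphi(m)\le n^{14\tau k}k^{CJ}\sum_{i\le6J}m^in^{-\tau\max(i,J)}
\le n^{14\tau k}k^{C'J}n^{-\varepsilon J}.
\]
The same argument applies to $V_{\le J}$, with order of vanishing $\tau i$. It gives
$\E\|\mathbf V\|_{\mathrm F}^2\le n^{14\tau k}k^{C'J}$. For small $c_0$ and large $n$, we
have $n^{14\tau k}k^{C'J}\le n^{\varepsilon J/100}$. So with high probability
$\|F([m])\|\le\frac12$ and $\|\mathbf V\|^2\le n^{\varepsilon J/50}$.

Finally let $h\in H_{\le k}([m])$. Then $\cN(A)h=0$, and so $\tPi(A)h=h$, for every
$A\subseteq[m]$. Therefore $\tPi_{\le J}([m])h=h$, and
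\[
h^\top\mathbf V^\top M_{\le J}([m])\mathbf Vh=|h|^2+h^\top F([m])h\ge\tfrac12|h|^2.
\qedhere
\]
\end{proof}

\begin{thebibliography}{BHKKMP19}
\bibitem[BHKKMP19]{BHKKMP19} B.~Barak, S.~Hopkins, J.~Kelner, P.~Kothari, A.~Moitra and
A.~Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem.
\emph{SIAM J. Comput.} 48, 2019.
\bibitem[BLNvH25]{BLNvH25} A.~Bandeira, K.~Lucca, P.~Nizi\'c-Nikolac and R.~van Handel.
Matrix chaos inequalities and chaos of combinatorial type. STOC 2025.
\bibitem[CGTvH24]{CGTvH24} C.-F.~Chen, J.~Garza-Vargas, J.~Tropp and R.~van Handel.
A new approach to strong convergence. arXiv:2405.16026.
\bibitem[dlCPTX26]{dlCPTX26} S.~de la Cerda, A.~Potechin, M.~Tulsiani and J.~Xu.
Sharp phase transition for ellipsoid fitting. arXiv:2608.12415.
\bibitem[DKPP24]{DKPP24} I.~Diakonikolas, S.~Karmalkar, S.~Pang and A.~Potechin.
Sum-of-squares lower bounds for non-Gaussian component analysis. FOCS 2024.
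\bibitem[DX14]{DX14} C.~Dunkl and Y.~Xu. \emph{Orthogonal Polynomials of Several
Variables}. Second edition, Cambridge University Press, 2014.
\bibitem[GJJPR20]{GJJPR20} M.~Ghosh, F.~G.~Jeronimo, C.~Jones, A.~Potechin and
G.~Rajendran. Sum-of-squares lower bounds for Sherrington--Kirkpatrick via planted affine
planes. FOCS 2020.
\bibitem[HK22]{HK22} J.-T.~Hsieh and P.~Kothari. Algorithmic thresholds for refuting
random polynomial systems. SODA 2022.
\bibitem[HP93]{HP93} U.~Haagerup and G.~Pisier. Bounded linear operators between
$C^*$-algebras. \emph{Duke Math. J.} 71, 1993.
\bibitem[JX03]{JX03} M.~Junge and Q.~Xu. Noncommutative Burkholder/Rosenthal
inequalities. \emph{Ann. Probab.} 31, 2003.
\bibitem[KPX24]{KPX24} P.~Kothari, A.~Potechin and J.~Xu. Sum-of-squares lower bounds for
independent set in ultra-sparse random graphs. STOC 2024; arXiv:2406.18429.
\bibitem[MRX20]{MRX20} S.~Mohanty, P.~Raghavendra and J.~Xu. Lifting sum-of-squares lower
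bounds: degree-2 to degree-4. STOC 2020.
\bibitem[PR20]{PR20} A.~Potechin and G.~Rajendran. Machinery for proving sum-of-squares
lower bounds on certification problems. Preprint, 2020.
\bibitem[PTVW23]{PTVW23} A.~Potechin, P.~Turner, P.~Venkat and A.~Wein. Near-optimal
fitting of ellipsoids to random points. COLT 2023.
\end{thebibliography}

\appendix
\section{Deferred proofs from the introduction}\label{app}

\begin{proof}[Proof of Corollary~\ref{cor:pap}]
Planted affine planes is the $(1,2)$-system. For the second statement, let $G$ be the
$m\times n$ matrix with rows $g_u$. Its column space is a uniformly random subspace of
dimension $n$, and $m\le n^{2-\Omega(\varepsilon)}$. Push $\pE$ forward along the linear map
$z=Gx/\sqrt n$. The result satisfies $z_u^2=1$ for all $u$, and it satisfies every linear
equation that defines the subspace.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
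Condition on $\beta$ and put $\theta=1/(n(1+|\beta|))$. Let $g_u'$ be $g_u$ with
$\theta\beta_u$ subtracted from its entry $(1,\dots,1)$. The law of $(g_u')$ is within total
variation distance $1/n$ of the law of $(g_u)$. So with high probability, the $(r,1)$-system
for $(g_u')$ has a pseudo-expectation of degree $2k$. Substitute $z=\theta^{-1/r}x_1x$. On
the cube,
\[
\langle g_u,z^{\otimes r}\rangle-\beta_u=\theta^{-1}x_1^r\,\langle g_u',x^{\otimes r}\rangle.
\]
So the push-forward is a pseudo-expectation of degree at least $k$ for the given system.
\end{proof}

\begin{proof}[Proof of the first claim in Remark~\ref{rem:tight}]
Let $\mathcal S\subseteq\cF_{\le\tau}$ be the span of the functions
$h_s(n^{-r/2}\langle g,x^{\otimes r}\rangle)$ over all tensors $g$. A nonzero linear
functional on $\mathcal S$, applied to these functions, is a nonzero polynomial in $g$. So
any $\dim\mathcal S\le(n+1)^\tau$ of the $\rho_u$ almost surely span $\mathcal S$. Taking the
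part of top degree in $g$ shows that $\mathcal S$ contains every
$\langle g,x^{\otimes r}\rangle^s$, and in particular $x_1^\tau$. Hence
$1=x_1^\tau\cdot x_1^\tau$ lies in $\cI_{2\tau}([m])$.
\end{proof}

\end{document}
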